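\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\theoremstyle{definition}
\newtheorem{Ex}[Prop]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\inner}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\SL}{SL}
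\DeclareMathOperator{\SO}{SO}

\begin{document}

\title[Resonances in arbitrary rank]{Resonances in arbitrary rank:\\ standard multiplicities and symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the resolvent of the Heckman-Opdam Laplacian for a positive or standard multiplicity function on a root system of any rank. We prove that it continues analytically along every path which avoids an explicit discrete set. As an application, we determine the resonances of the Laplacian on all Riemannian symmetric spaces $G/K$ of the non-compact type. The continued resolvent has terms with simple poles if and only if $\rk G=\rk K$. We find all these poles and the spherical functions occurring in their residues. We also list the remaining spaces for which poles appear at branch points.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

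Let $X=G/K$ be a Riemannian symmetric space of the non-compact type and of rank $r$, and let $\Delta$ be its non-negative Laplacian. The spectrum of $\Delta$ is $[|\rho|^2,\infty)$, so the resolvent
\[
R(s)=(\Delta-|\rho|^2+s)^{-1}
\]
is holomorphic off $(-\infty,0]$. When applied to compactly supported functions, it can be continued across this cut. The poles of the continuation are the resonances of $X$. They take the place of eigenvalues, and their residues produce representations of $G$.

The same question arises in the theory of Heckman and Opdam, where $X$ is replaced by a root system $\Sigma$ with a multiplicity function $m$. In type $BC$ one may allow the standard multiplicities of \cite{HS}, which can be negative on the long roots and which occur for vector bundles over $X$. Narayanan and Pasquale \cite{NP} extended to these multiplicities the positivity, the asymptotics and the boundedness criterion for the hypergeometric functions. The defining inequalities of a standard multiplicity keep the poles of the Plancherel density away from the unitary spectrum. This paper describes what those poles contribute beyond the spectrum.

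In rank one, the resonances and their residues were found by Miatello and Will \cite{MW} and by Hilgert and Pasquale \cite{HP}. In higher rank, Mazzeo and Vasy \cite{MV} and Strohmaier \cite{St} continued the resolvent up to the first singularities of the Plancherel density. Their results do not decide whether resonances exist. Hilgert, Pasquale and Przebinda then treated three families in rank two: $\SL(3,\R)/\SO(3)$ in \cite{HPP1}, products of two spaces of rank one in \cite{HPP2}, and the types $BC_2$ and $C_2$, except $\SO_0(p,2)$ with $p$ odd, in \cite{HPP3}. To our knowledge, the problem has remained open for every irreducible space of rank at least three whose Plancherel density has poles.

The poles of the Plancherel density lie on real affine hyperplanes. Let $\cS\subset[0,\infty)$ consist of $0$ and of the squared distances from the origin to the non-empty intersections of these hyperplanes. This set is closed and discrete. Fix a smooth compactly supported function $f$ and a point $x$. A \emph{branch} of the resolvent is an analytic continuation of $s\mapsto R(s)f(x)$ along a path in $\C\setminus\cS$. We write $\Lambda^+$ for the set of dominant weights defined in Section~\ref{sec:notation}.

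\begin{Main}\label{thm:A}
Let $m$ be a positive multiplicity function on any root system, or a standard multiplicity function on $BC_r$.
\begin{enumerate}
\item The resolvent continues along every path in $\C\setminus\cS$.
\item Near $s_0\in\cS\setminus\{0\}$, every branch is a polynomial in $(s-s_0)^{\pm1/2}$ and $\log(s-s_0)$ with holomorphic coefficients.
\item Suppose that $m$ lies outside the countably many hyperplanes excluded in \eqref{eq:generic}. Let $\mu\in\Lambda^+$ and $s_0=|\rho+\mu|^2$. Then, for suitable $f$ and $x$, some branch is asymptotic at $s_0$ to $A/(s-s_0)$ with $A\neq0$.
\end{enumerate}
\end{Main}

For symmetric spaces the answer is governed by the integer
\[
\delta=\rk G-\rk K,
\]
where $\rk G$ is the complex rank. We denote by $f\times\varphi_\lambda$ the convolution of $f$ with the spherical function $\varphi_\lambda$.

\begin{Main}\label{thm:B}
Let $X=G/K$ be any Riemannian symmetric space of the non-compact type.
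\begin{enumerate}
\item Near $s_0\in\cS\setminus\{0\}$, every branch has the form
\[
\frac{A}{s-s_0}+\frac{B(s)}{\sqrt{s-s_0}}+C(s)\log(s-s_0)+H(s)
\]
with $B,C,H$ holomorphic. We have $A=0$ if $\delta\geq1$, $B(s_0)=0$ if $\delta\geq2$, and $C(s_0)=0$ if $\delta\geq3$.
\item Let $\delta=0$, and let $\cL$ be the set of points at which the Plancherel density has a pole of order $r$; see \eqref{eq:L}. Then
\[
A=\sum_{\lambda}\gamma_\lambda\,(f\times\varphi_\lambda)(x),
\]
where $\lambda$ runs over the dominant elements of $\cL$ with $|\lambda|^2=s_0$, and the constants $\gamma_\lambda$ depend only on the path. For every such $\lambda$ there is a path with $\gamma_\lambda\neq0$. Moreover, $\rho+\Lambda^+\subset\cL$.
\item Let $\delta=1$. Then $B(s_0)\neq0$ for some $s_0$, $f$, $x$ and some branch if and only if $X$ is the product of
\[
\SL(3,\R)/\SO(3)\quad\text{or}\quad \SO_0(q,q)/(\SO(q)\times\SO(q)),\quad q\geq3\text{ odd},
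\]
with a possibly trivial space for which $\delta=0$.
\end{enumerate}
\end{Main}

Call $s_0$ a \emph{resonance} if $A\neq0$ for some $f$, $x$ and some branch. Then resonances exist exactly when $G$ has a discrete series, and they are precisely the numbers $|\lambda|^2$ with $\lambda\in\cL$. They include the spectrum of the compact dual of $X$, shifted by $|\rho|^2$. Unlike in \cite{HP,HPP2,HPP3}, there can be further resonances, whose residues have infinite rank; see Example~\ref{ex:Sp2}. The singularities in (c) become poles after passing to the variable $\sqrt{s-s_0}$. The resonances found in \cite{HPP1} are of this kind.

The proof has three steps. We first reduce the resolvent to finitely many elementary integrals, which satisfy a triangular system of differential equations. Next we express certain iterated monodromies of this system as sums of residues along flags of affine subspaces. Finally, for symmetric spaces, we bound the order of the poles of the Plancherel density and show that the sums over flags cannot all cancel.

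The first two steps adapt ideas from the theory of Landau singularities and of Schl\"afli and one-loop integrals \cite{Ph,Ao,ABDG}. The comparison of pole order with codimension is modelled on the residual subspaces of \cite{HO} and on the logarithmic forms of \cite{ESV}. We prove the statements needed here directly. We do not compute the constants $\gamma_\lambda$ on each individual branch. For non-geometric multiplicities which violate \eqref{eq:generic}, we obtain only parts (a) and (b) of Theorem~\ref{thm:A}.

Section~\ref{sec:notation} fixes the notation, and Section~\ref{sec:means} contains the analysis. Section~\ref{sec:applications} completes the proof of Theorem~\ref{thm:A} and extends the continuation to homogeneous vector bundles. Theorem~\ref{thm:B} is proved in Section~\ref{sec:geometric}.

\section{Notation and preliminaries}\label{sec:notation}

\subsection{Root systems}
Let $\fa$ be a Euclidean space of dimension $r$, and let $\Sigma$ be a root system spanning $V=\fa^*$, with Weyl group $W$. The inner product is extended bilinearly to $V_\C$, and $\lambda_\alpha=\inner{\lambda}{\alpha}/\inner{\alpha}{\alpha}$. Let $\Sigma_*$ be the set of roots $\beta$ with $2\beta\notin\Sigma$. For $\beta\in\Sigma_*$ put
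\[
a_\beta=\frac{m_{\beta/2}}4+\frac12,\qquad b_\beta=\frac{m_{\beta/2}}4+\frac{m_\beta}2,
\]
where $m_{\beta/2}=0$ if $\beta/2\notin\Sigma$. A multiplicity function $(m_{\rm s},m_{\rm m},m_{\rm l})$ on $BC_r$ is \emph{standard} if $m_{\rm s}>0$, $m_{\rm m}>0$ and $m_{\rm s}+2m_{\rm l}>0$. We always assume that $m$ is positive or standard. Then $a_\beta>0$ and $b_\beta>0$.

We have $\rho=\sum_{\beta\in\Sigma_*^+}b_\beta\beta$, and $\rho_\beta=b_\beta$ for the simple roots $\beta$ of $\Sigma_*^+$. Let $\Lambda$ be the lattice of all $\mu\in V$ with $\mu_\beta\in\Z$ for every $\beta\in\Sigma_*$, and let $\Lambda^+$ be the set of its dominant elements.

\subsection{The Plancherel density}
By the Gindikin-Karpelevich formula, $(c(\lambda)c(-\lambda))^{-1}$ is a constant multiple of $p(\lambda)=\prod_{\beta\in\Sigma_*^+}p_\beta(\lambda_\beta)$, where
\begin{equation}\label{eq:p}
p_\beta(z)=z\sin(2\pi z)\,\Gamma(a_\beta+z)\Gamma(a_\beta-z)\Gamma(b_\beta+z)\Gamma(b_\beta-z).
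\end{equation}
The function $p$ is $W$-invariant. Its poles lie on the complexifications of real affine hyperplanes, which we call \emph{polar}. These hyperplanes have three properties: they form a locally finite family, none of them contains $0$, and at most $N_0$ of them pass through any point, counted with multiplicity. Here $N_0=2|\Sigma_*^+|$.

A \emph{flat} is $V$ or a non-empty intersection of polar hyperplanes. The \emph{center} $\lambda_E$ of a flat $E$ is its point nearest to $0$, and $s_E=|\lambda_E|^2$. Thus $\cS$ is the set of all numbers $s_E$.

\subsection{The resolvent}
Let $F_\lambda$ be the hypergeometric function, and let $\Delta$ be the negative of the Heckman-Opdam Laplacian on $W$-invariant functions. For $f\in C_c^\infty(\fa)^W$ the inversion formula gives, up to a constant factor,
\begin{equation}\label{eq:R}
R(s)f(x)=\int_V\frac{\omega(i\xi)}{s+|\xi|^2}\,d\xi,\qquad \omega=\Psi p.
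\end{equation}
Here $\Psi(\lambda)=\widehat f(\lambda)F_\lambda(x)$, and $\widehat f$ is the hypergeometric Fourier transform. See \cite{Op} for positive multiplicities and \cite{HS,HOS} for standard ones. On a symmetric space, \eqref{eq:R} holds for all $f\in C_c^\infty(X)$ with $\Psi(\lambda)=(f\times\varphi_\lambda)(x)$; see \cite[Ch.~III]{He3}.

In both cases $\Psi$ is entire, $W$-invariant and rapidly decreasing on $iV$. By applying an invariant differential operator to $f$, we can multiply $\Psi$ by any $W$-invariant polynomial. For each $\lambda$ there are $f$ and $x$ with $\Psi(\lambda)\neq0$. In particular, the values of $\Psi$ on distinct $W$-orbits are linearly independent as functions of $(f,x)$.

For a function $\omega$ holomorphic near $0$, define
\[
M_\omega(s)=\int_{|\xi|=1}\omega(\sqrt s\,\xi)\,d\xi,\qquad D_\omega(s)=s^{r/2-1}M_\omega(s).
\]
The function $M_\omega$ is holomorphic near $0$. If $\omega=\Psi p$, it is also holomorphic off $[0,\infty)$, because $\sqrt s\,\xi$ then lies on no polar hyperplane. The principal branch of $D_\omega$ is its continuation from small $s>0$ to the upper half-plane.

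\begin{Lemma}\label{lem:RD}
Suppose that $D_\omega$ continues along every path in $\C\setminus\cS$. Then so does \eqref{eq:R}. Near $s_0>0$, each branch of the resolvent is a holomorphic function plus a linear combination of branches of $D_\omega$. Conversely, each branch of $D_\omega$ is a multiple of the difference of two branches of the resolvent. The paths and constants involved do not depend on $\Psi$.
\end{Lemma}

\begin{proof}
In polar coordinates, \eqref{eq:R} equals $\frac12\int_0^\infty t^{r/2-1}M_\omega(-t)(s+t)^{-1}dt$. By deforming the path of integration, this function continues across the negative axis from either side. The two continuations differ by $\pm\pi i(-s)^{r/2-1}M_\omega(s)$. So each crossing of the negative axis adds a non-zero multiple of a branch of $D_\omega$. All assertions follow, since \eqref{eq:R} itself is holomorphic at $s_0$.
\end{proof}

\section{Spherical means of meromorphic functions}\label{sec:means}

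In this section we use only the three properties of the polar hyperplanes listed above. We denote by $B_T$ the Hermitian ball of radius $T$ about $0$ in $V_\C$.

\subsection{Analytic continuation}
Write a polar hyperplane as the zero set of
\[
\ell_j(\lambda)=k_j-\inner{\nu_j}{\lambda},\qquad |\nu_j|=1,\quad k_j>0.
\]
For a finite multiset $J$ of polar hyperplanes, let $\ell_J=\prod_{j\in J}\ell_j$, $D_J=D_{1/\ell_J}$ and $d_J=r-|J|$. Let $J-j$ be $J$ with one copy of $j$ removed. If the members of $J$ intersect in a flat $E_J$, write $\lambda_J$ and $s_J$ for $\lambda_{E_J}$ and $s_{E_J}$. Then $\lambda_J=\sum_{j\in J}c_j\nu_j$ for some real numbers $c_j=c_j(J)$, and
\begin{equation}\label{eq:c}
\sum_{j\in J}c_j\ell_j(\lambda)=s_J-\inner{\lambda_J}{\lambda}.
\end{equation}

\begin{Lemma}\label{lem:reduce}
Suppose that $J$ has non-empty intersection and that $h$ is holomorphic on $B_T$. Then
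\[
D_{h/\ell_J}=gD_J+\sum_{j\in J}D_{h_j/\ell_{J-j}},
\]
where the $h_j$ are holomorphic on $B_{T/4}$ and $g$ is holomorphic for $|s|<T^2/16$. If $|\lambda_J|<T/4$, we can take $g(s_J)=h(\lambda_J)$.
\end{Lemma}

\begin{proof}
If $|\lambda_J|\geq T/4$, the function \eqref{eq:c} has no zero on $B_{T/4}$. We divide $h$ by it and take $g=0$.

Let $|\lambda_J|<T/4$. Denote by $u$ the orthogonal projection of $\lambda$ onto the direction of $E_J$. The orthogonal group of this direction preserves $\ell_J$ and the unit sphere. The average of $h(\lambda_J+u)$ over this group has the form $g_0(\inner uu)$, where $g_0$ is holomorphic on the disc of radius $9T^2/16$ and $g_0(0)=h(\lambda_J)$. So $h(\lambda_J+u)-g_0(\inner uu)$ contributes nothing to $D_{h/\ell_J}$. The function
\[
h(\lambda)-h(\lambda_J+u)+g_0(\inner uu)-g_0(\inner\lambda\lambda-s_J)
\]
is holomorphic on $B_{T/2}$ and vanishes on $E_J$. Taylor's formula along the segment from $\lambda_J+u$ to $\lambda$ writes it on $B_{T/4}$ as $\sum_jh_j\ell_j$. The lemma follows with $g(s)=g_0(s-s_J)$.
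\end{proof}

By iteration,
\begin{equation}\label{eq:masters}
D_{h/\ell_J}=\sum_{I\subset J}g_ID_I,\qquad g_I\text{ holomorphic for }|s|<16^{-|J|-1}T^2,
\end{equation}
and $g_J(s_J)=h(\lambda_J)$ if $s_J$ lies in this disc.

\begin{Lemma}\label{lem:ode}
The functions $Y_J=D_J$ satisfy the system
\begin{equation}\label{eq:system}
Z_J'=\frac{d_J}2\,Y_J,\qquad\text{where}\quad Z_J=(s-s_J)Y_J+\sum_{j\in J}c_jY_{J-j}.
\end{equation}
Moreover, $Z_J(s)\to0$ as $s\to0$.
\end{Lemma}

\begin{proof}
The vector field $(\xi-\lambda_J)/\ell_J(\xi)$ has divergence $d_J/\ell_J$. Apply the divergence theorem on the real ball of radius $\sqrt s$, for small $s>0$. On its boundary, \eqref{eq:c} gives $\inner{\xi-\lambda_J}{\xi}=s-s_J+\sum_jc_j\ell_j(\xi)$. Hence $Z_J(s)=\frac{d_J}2\int_0^sD_J(t)\,dt$.
\end{proof}

The system can also be written as
\begin{equation}\label{eq:ode}
(s-s_J)Y_J'+\Big(1-\frac{d_J}2\Big)Y_J=-\sum_{j\in J}c_jY_{J-j}'.
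\end{equation}
It is triangular, and the homogeneous equation has the solution $(s-s_J)^{d_J/2-1}$.

\begin{proof}[Proof of Theorem~\ref{thm:A}(a) and (b)]
By \eqref{eq:ode} and induction on $|J|$, the function $D_J$ continues along every path which avoids the points $s_I$ with $I\subset J$. The class of germs described in (b) is stable under differentiation, integration and multiplication by half-integral powers of $s-s_J$. So every branch of $D_J$ belongs to this class.

On $B_T$ we have $\omega=h/\ell_J$ for a holomorphic $h$ and a finite multiset $J$. If $J$ has empty intersection, then $1$ is a linear combination of the $\ell_j$, and we can lower $|J|$. So $\omega$ is a sum of such fractions in which $J$ has non-empty intersection, and hence $|J|\leq N_0$. By \eqref{eq:masters}, both assertions hold for $D_\omega$ on the disc $|s|<16^{-N_0-1}T^2$. Let $T\to\infty$ and apply Lemma~\ref{lem:RD}.
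\end{proof}

\subsection{Logarithmic functions}
For a meromorphic function $\omega$ and a flat $E$, let $\ord_E\omega$ be the order of vanishing of its denominator minus that of its numerator, at a generic point of $E$. Let $0\leq n\leq r$. We say that $\omega$ is \emph{$n$-logarithmic} on a ball if its poles there lie on polar hyperplanes and
\[
\ord_E\omega\leq\min(n,\codim E)
\]
for every flat $E$ meeting the ball. A set of hyperplanes is \emph{independent} if their normals are linearly independent.

\begin{Lemma}\label{lem:log}
A function which is $n$-logarithmic on a ball is a finite sum $\sum_Jh_J/\ell_J$, where each $J$ is an independent set with $|J|\leq n$ and each $h_J$ is holomorphic on the ball.
\end{Lemma}

\begin{proof}
We prove this for any finite family of affine hyperplanes, by induction on the dimension and on the number of hyperplanes. The case $n=0$ is clear, and so is the case in which no hyperplane meets the ball.

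Let $H=\{\ell=0\}$ be one of the hyperplanes meeting the ball. Restriction to $H$ cannot lower the order of vanishing of the numerator along a flat $E\subset H$. So $(\ell\omega)|_H$ is $(n-1)$-logarithmic for the traces on $H$ of the other hyperplanes, and it has a decomposition of the required form. Lift each trace to a hyperplane of the family, extend the numerators to the ball by Cartan's theorem, and divide by $\ell$. We obtain a sum of the required form. This sum is itself $n$-logarithmic. Subtracting it from $\omega$ removes the pole along $H$.
\end{proof}

Fix $s_0>0$, and let $\cO$ be the ring of holomorphic germs at $s_0$. For an integer $d\geq0$ put
\[
e_d=\begin{cases}(s-s_0)^{d/2-1}&\text{if $d=0$ or $d$ is odd},\\ (s-s_0)^{d/2-1}\log(s-s_0)&\text{if $d\geq2$ is even},\end{cases}
\qquad \cN_d=\cO+\sum_{k\geq d}\cO e_k.
\]
The quotient $\cN_d/\cN_{d+1}$ is spanned by $e_d$. The coefficient of $e_d$ in this quotient is the \emph{leading coefficient} of an element of $\cN_d$. For $d\geq1$, the primitives of the elements of $\cN_d$ lie in $\cN_{d+2}$.

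Let $J$ be independent, and let $\nu_j^\perp$ be the component of $\nu_j$ orthogonal to the other normals in $J$. The point $\lambda_{J-j}$ is the orthogonal projection of $\lambda_J$ onto the span of those normals. Therefore
\begin{equation}\label{eq:increment}
\lambda_J-\lambda_{J-j}=c_j\nu_j^\perp,\qquad s_J-s_{J-j}=c_j^2|\nu_j^\perp|^2.
\end{equation}

\begin{Lemma}\label{lem:local}
Let $(Y_J)$ be any solution of \eqref{eq:system}, indexed by independent sets. If $s_J=s_0$, then $Y_J\in\cO+\C e_{d_J}$. If $s_J\neq s_0$, then $Y_J\in\cN_{d_J+1}$ and $Z_J\in\cN_{d_J+3}$.
\end{Lemma}

\begin{proof}
Let $s_J=s_0$. If $c_j\neq0$, then $s_I\leq s_{J-j}<s_0$ for all $I\subset J-j$, by \eqref{eq:increment}. So the right-hand side of \eqref{eq:ode} is holomorphic at $s_0$. Solving in power series gives the first assertion.

Let $s_J\neq s_0$. By induction, $\sum_jc_jY_{J-j}\in\cN_{d_J+1}$. The equation
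\[
Z_J'=\frac{d_J}{2(s-s_J)}\Big(Z_J-\sum_jc_jY_{J-j}\Big)
\]
has coefficients holomorphic at $s_0$. Hence $Z_J\in\cN_{d_J+3}$, and then $Y_J\in\cN_{d_J+1}$.
\end{proof}

\subsection{Leading singularities}
Let $\omega=\sum_Jh_J/\ell_J$ be $n$-logarithmic, with $n\geq1$, and let $E$ be a flat of codimension $n$ meeting the ball. Put
\[
q_E(\omega)=\sum_{J:\,E_J=E}\frac{h_J(\lambda_E)}{\ell_J}.
\]
This rational function does not depend on the decomposition. Indeed, for generic $u\in E$ and $v$ normal to $E$,
\begin{equation}\label{eq:transversal}
\lim_{\varepsilon\to0}\varepsilon^n\omega(u+\varepsilon v)=\sum_{J:\,E_J=E}\frac{h_J(u)}{\ell_J(\lambda_E+v)},
\end{equation}
and the right-hand side is holomorphic in $u$. For holomorphic $h$ we have $q_E(h\omega)=h(\lambda_E)q_E(\omega)$.

Let $0=t_0<t_1<\dots<t_n$. A \emph{flag of type $t$} is a chain of flats $V=E_0\supset E_1\supset\dots\supset E_n$ with $\codim E_i=i$ and $s_{E_i}=t_i$. The residue from $E_{i-1}$ to $E_i$ is the operation $\omega\mapsto(\ell\omega)|_{E_i}$. Here $\ell$ is the affine function on $E_{i-1}$ which vanishes on $E_i$, has a gradient of length one, and is positive at $\lambda_{E_{i-1}}$. By \eqref{eq:increment}, the residue of $1/\ell_j$ from $E_{J-j}$ to $E_J$ is
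\begin{equation}\label{eq:res}
\sgn(c_j)/|\nu_j^\perp|.
\end{equation}
Composing the $n$ residues along a flag turns $q_{E_n}(\omega)$ into a number. Let $\Res_t\omega$ be the sum of these numbers over all flags of type $t$.

\begin{Prop}\label{prop:leading}
Let $\omega$ be $n$-logarithmic on $B_T$. Consider paths in the disc $|s|<16^{-n-1}T^2$, and a point $s_0>0$ of this disc.
\begin{enumerate}
\item Every branch of $D_\omega$ at $s_0$ lies in $\cN_{r-n}$. Its leading coefficient is the sum of the leading coefficients of the corresponding branches of $D_{q_E(\omega)}$, over the flats $E$ of codimension $n$ with $s_E=s_0$.
\item If $t_n=s_0$, there is a linear combination of branches, independent of $\omega$, whose leading coefficient is $\Res_t\omega$.
\end{enumerate}
\end{Prop}

\begin{proof}
By Lemma~\ref{lem:log} and \eqref{eq:masters}, we have $D_\omega=\sum_Jg_JD_J$, summed over independent sets with $|J|\leq n$. If $|J|=n$ and $s_J=s_0$, then $g_J(s_0)=h_J(\lambda_J)$. By Lemma~\ref{lem:local}, all the other terms lie in $\cN_{r-n+1}$. This proves (a).

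For (b), we regard solutions of \eqref{eq:system} as functions on the upper half-plane. Let $Y^0=(D_J)$ be the principal branch. For $1\leq i\leq n-1$, let $Y^i$ be the continuation of $Y^{i-1}$ once around $t_i$, minus $Y^{i-1}$. Define numbers $y_J$ by $y_\emptyset=1$ and, for $|J|=i\geq1$, by
\[
y_J=\sum_{j\in J}\frac{c_j}{\sqrt{t_i-t_{i-1}}}\,y_{J-j}\quad\text{if }s_J=t_i,\qquad y_J=0\quad\text{otherwise}.
\]
By \eqref{eq:increment} and \eqref{eq:res}, we have $y_J=\Res_t(1/\ell_J)$ when $|J|=n$. We claim that there are constants $\kappa_i\neq0$, depending only on $i$ and $r$, such that
\begin{itemize}
\item[(i)] $Y_J^i=0$ if $|J|<i$;
\item[(ii)] $Y_J^i=\kappa_iy_J(s-t_i)^{d_J/2-1}$ if $|J|=i$;
\item[(iii)] $Z_J^i\to0$ as $s\to t_i$, if $|J|=i+1$ and $s_J\neq t_i$.
\end{itemize}
For $i=0$ this follows from Lemma~\ref{lem:ode}. Assume it for some $i\leq n-1$, and consider $Y^i$ near $t_{i+1}$.

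If $|J|\leq i$, then $Y_J^i$ is holomorphic at $t_{i+1}$. By \eqref{eq:ode}, the same holds if $|J|=i+1$ and $s_J\neq t_{i+1}$. Suppose that $|J|=i+1$ and $s_J=t_{i+1}$. Put $d=d_J$ and $\tau=t_{i+1}-t_i$. By (ii),
\[
\sum_jc_jY_{J-j}^i=\kappa_i\sqrt\tau\,y_J\,(s-t_i)^{(d-1)/2}.
\]
Together with (iii), this determines $Y_J^i$. Let
\[
u_d(z)=z^{(d-1)/2}\int_{S^d}\frac{d\xi}{1-\sqrt z\,\xi_1},
\]
where $d\xi$ is the invariant probability measure. Lemma~\ref{lem:ode}, applied to one hyperplane in $\R^{d+1}$, gives after a change of scale
\[
Y_J^i(s)=\kappa_iy_J\,\tau^{d/2-1}\,u_d\big((s-t_i)/\tau\big).
\]
The integral defining $u_d$ is a power series in $z$ with positive coefficients and radius of convergence $1$. So it is singular at $z=1$. By Lemma~\ref{lem:local}, there is $\kappa_i'\neq0$, depending only on $i$ and $r$, such that
\begin{equation}\label{eq:step}
Y_J^i\in\cO+\kappa_i'y_Je_d\qquad\text{at }t_{i+1}.
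\end{equation}

If $i+1<n$, then $d\geq1$. Continuation around $t_{i+1}$ then changes $e_d$ by a non-zero multiple of $(s-t_{i+1})^{d/2-1}$. This gives (i) and (ii) for $i+1$. If $s_J\neq t_{i+1}$, Lemma~\ref{lem:local} shows that $Z_J^i\in\cN_3$ at $t_{i+1}$. Its limit there is unchanged by the continuation, which gives (iii). The claim follows.

The functions $g_J$ are single-valued, so $\sum_Jg_JY_J^{n-1}$ is a linear combination of branches of $D_\omega$. By \eqref{eq:step} with $i=n-1$, its leading coefficient at $s_0$ is
\[
\kappa_{n-1}'\sum_{|J|=n}h_J(\lambda_J)y_J=\kappa_{n-1}'\Res_t\omega.\qedhere
\]
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Generic multiplicities}
The hypothesis of Theorem~\ref{thm:A}(c) is that, for every $\beta\in\Sigma_*^+$,
\begin{equation}\label{eq:generic}
2\rho_\beta\notin\Z,\qquad\rho_\beta-a_\beta\notin\Z,\qquad\text{and}\quad\rho_\beta-b_\beta\notin\Z\ \text{ unless $\beta$ is simple}.
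\end{equation}
Each excluded expression is a non-constant affine function of $m$.

\begin{proof}[Proof of Theorem~\ref{thm:A}(c)]
Put $\lambda_0=\rho+\mu$, and choose $T$ with $16^{-r-1}T^2>s_0$. By \eqref{eq:p} and \eqref{eq:generic}, near $\lambda_0$ we have $p=h/\ell_J$ with $h(\lambda_0)\neq0$. The normals of the $r$ hyperplanes in $J$ are positive multiples of the simple roots.

Let $E$ be a flat which contains no point of $W\lambda_0$. There is an affine function vanishing on $E$ and at no point of $W\lambda_0$. The product of its $W$-translates is an invariant polynomial which vanishes on $E$ but not at $\lambda_0$. We can therefore choose $f$ and $x$ so that $\Psi(\lambda_0)\neq0$, while $\Psi$ vanishes to order $N_0$ along each such flat meeting $B_T$. Then $\omega$ is $r$-logarithmic on $B_T$, and $q_E(\omega)=0$ for every zero-dimensional flat $E$ in $B_T$ outside $W\lambda_0$.

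The inverse of the Gram matrix of any set of simple roots has non-negative entries. Hence $c_j(I)>0$ for all $j\in I\subset J$. By \eqref{eq:increment} and \eqref{eq:res}, each ordering of $J$ defines a flag, and the residue of $1/\ell_J$ along it is positive. Let $t$ be the type of one of these flags. By $W$-invariance, all points of $W\lambda_0$ contribute equally to $\Res_t\omega$, so $\Res_t\omega\neq0$. Apply Proposition~\ref{prop:leading} and Lemma~\ref{lem:RD}.
\end{proof}

\subsection{Homogeneous vector bundles}
The radial operators studied in \cite[Section~3]{NP} are conjugate to Heckman-Opdam operators. Theorem~\ref{thm:A} applies to them whenever the deformed multiplicity is standard. The continuation also holds without any condition on the $K$-type. In rank one this is known \cite{Ro}.

\beg{Cor}
Let $G$ be linear and let $\tau$ be any $K$-type. The resolvent of the Casimir operator on the associated bundle over $G/K$, applied to a smooth compactly supported section, continues along every path avoiding a closed discrete subset of $\R$.
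\end{Cor}

\begin{proof}
Harish-Chandra's Plancherel formula \cite[Ch.~XIII]{Kn1} writes this resolvent as a finite sum. The terms coming from the discrete series are rational in $s$. Each other term has the form \eqref{eq:R} on the dual of the split component of a cuspidal parabolic subgroup, with $s$ shifted by a real constant and with $\Psi$ entire. Its density is a polynomial times a product of tangents and cotangents of real linear forms, and it is regular on the unitary axis. So its polar hyperplanes have the three properties used in Section~\ref{sec:means}, and the proof of Theorem~\ref{thm:A}(a) applies to each term.
\end{proof}

\section{The geometric case}\label{sec:geometric}

From now on, $m$ is the multiplicity function of $X=G/K$.

\subsection{Roots of odd multiplicity}
Let $\Sigma_{\rm o}$ be the set of roots of odd multiplicity. We use two standard facts. First, suppose that $\beta$ and $\beta/2$ are roots. Then $m_{\beta/2}$ is even, $m_\beta$ is odd, and every root of odd multiplicity other than $\pm\beta$ is orthogonal to $\beta$; see the tables in \cite[Ch.~X]{He1}. Thus $\Sigma_{\rm o}\subset\Sigma_*$ is a reduced root system, and $b_\beta\in\frac12+\Z$ on its components of rank at least two.

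Second, $\Sigma_{\rm o}$ consists of the real roots of a maximally split Cartan subalgebra. By the theory of Cayley transforms \cite[Ch.~VI, \S7]{Kn2}, the largest number of mutually orthogonal roots in $\Sigma_{\rm o}$ is
\[
n=r-\delta.
\]

Since $2a_\beta$ and $2b_\beta$ are integers, the reflection formula for the gamma function turns \eqref{eq:p} into $p=\text{const}\cdot PQ$, where
\[
P(\lambda)=\prod_{\beta\in\Sigma_*^+}P_\beta(\lambda_\beta),\qquad Q(\lambda)=\prod_{\beta\in\Sigma_{\rm o}^+}\cot\pi(\lambda_\beta-b_\beta),
\]
\[
P_\beta(z)=z\prod_{\substack{k\in a_\beta+\Z\\|k|<a_\beta}}(z+k)\prod_{\substack{k\in b_\beta+\Z\\|k|<b_\beta}}(z+k).
\]
The zeros of $P_\beta$ lie in $(-b_\beta,b_\beta)$.

A \emph{grading} of a reduced root system $\Phi$ is a homomorphism $\chi\colon\Z\Phi\to\{\pm1\}$. A root $\gamma$ is \emph{non-compact} if $\chi(\gamma)=-1$. Put $\iota(\Phi)=-\sum_{\gamma\in\Phi^+}\chi(\gamma)$. In a simply laced system, all roots count as long.

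\begin{Lemma}\label{lem:count}
Let $\Phi$ be irreducible. If $\gamma$ is a long non-compact root, then $\iota(\Phi)=1+\iota(\Phi\cap\gamma^\perp)$. If there is no such root, then $\iota(\Phi)\leq0$. Consequently, every graded reduced root system $\Phi$ contains at least $\iota(\Phi)$ mutually orthogonal roots.
\end{Lemma}

\begin{proof}
Up to sign, the roots which are neither proportional nor orthogonal to $\gamma$ are those $\eta$ with $\inner{\eta}{\gamma^\vee}=1$. The involution $\eta\mapsto\gamma-\eta$ permutes them and reverses $\chi$. This proves the first assertion.

Suppose that $\chi=1$ on all long roots. These form at least half of $\Phi$, except in type $C_k$. In that type we have $\chi(\epsilon_i\pm\epsilon_j)=\chi_i\chi_j$ for suitable signs $\chi_i$, so $\iota(\Phi)=-(\sum_i\chi_i)^2$. The last assertion follows by induction on the rank.
\end{proof}

Let $E$ be a flat, and let $N$ be the linear subspace normal to $E$. Let $\Phi_E$ be the set of linear forms $\gamma(\lambda)=2\lambda_\beta$, with $\beta\in\Sigma_{\rm o}\cap N$, for which $\gamma(\lambda_E)\in\Z$. This is a reduced system of coroots. Put $\chi(\gamma)=-1$ if the corresponding cotangent has a pole along $E$, and $\chi(\gamma)=1$ if it vanishes on $E$. On the components of $\Sigma_{\rm o}$ of rank at least two, $\chi(\gamma)=(-1)^{\gamma(\lambda_E)}$. So $\chi$ is a grading, and $\ord_EQ=\iota(\Phi_E)$.

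\begin{Lemma}\label{lem:density}
The function $p$ is $n$-logarithmic on every ball. Let $n\geq1$, and let $E$ be a flat of codimension $n$ with $q_E(p)\neq0$. Then $\lambda_E$ is regular, $\iota(\Phi_E)=n$, and $N$ is spanned by $n$ orthogonal roots of $\Sigma_{\rm o}$. Moreover, $q_E(p)$ is a non-zero multiple of
\begin{equation}\label{eq:q}
q=\prod_{\gamma\in\Phi_E^+}\big(\gamma-\gamma(\lambda_E)\big)^{\chi(\gamma)}.
\end{equation}
No other such flat has the same center.
\end{Lemma}

\begin{proof}
Let $\varpi(\lambda)=\prod_{\beta\in\Sigma_*^+}\lambda_\beta$. It divides $P$. By \eqref{eq:p}, the poles of $p/\varpi$ lie on polar hyperplanes. By Lemma~\ref{lem:count}, $\iota(\Phi_E)\leq\min(n,\codim E)$ for every flat $E$. Hence $p/\varpi$ and $p$ are $n$-logarithmic. The identity $q_E(p)=\varpi(\lambda_E)q_E(p/\varpi)$ shows that $\lambda_E$ is regular.

By \eqref{eq:transversal}, we have $\ord_Ep=n$. So $\iota(\Phi_E)=n$, and no factor of $P$ vanishes identically on $E$. Lemma~\ref{lem:count} gives the $n$ orthogonal roots. The limit \eqref{eq:transversal} is then a non-zero constant times $q(\lambda_E+v)$ times the value at $u$ of
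\begin{equation}\label{eq:rest}
\prod_{\beta\in\Sigma_*^+\setminus N}p_\beta(\lambda_\beta)\Big|_E.
\end{equation}
This proves \eqref{eq:q}.

Finally, the product of the reflections in the $n$ orthogonal roots is an element of $W$ which sends $\lambda_E$ to $-\lambda_E$. Its $(-1)$-eigenspace is $N$. Since $\lambda_E$ is regular, this element is determined by $\lambda_E$. Hence so are $N$ and $E$.
\end{proof}

\subsection{Absence of cancellation}
The function \eqref{eq:q} depends only on the component of $\lambda$ in $N$. So the flags ending at $E$ can be identified with complete flags in $N$ ending at $\lambda_E$.

\begin{Lemma}\label{lem:nonzero}
Let $\Phi$ be a graded reduced root system of linear forms on an $n$-dimensional Euclidean space $N$, with $\iota(\Phi)=n$. Let $\lambda_0\in N$ satisfy $\gamma(\lambda_0)\in\Z\setminus\{0\}$ for all $\gamma\in\Phi$. Put
\[
q=\prod_{\gamma\in\Phi^+}\big(\gamma-\gamma(\lambda_0)\big)^{\chi(\gamma)}.
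\]
Then $\Res_tq\neq0$ for some $t$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:count}, $q$ is $n$-logarithmic with respect to its own polar hyperplanes, and each component of $\Phi$ has $\iota$ equal to its rank. Consider the formal sum of words
\[
\sigma(q)=\sum_t(\Res_tq)\,[\,t_1-t_0\,|\,t_2-t_1\,|\cdots|\,t_n-t_{n-1}\,],
\]
whose letters are positive real numbers. We show that $\sigma(q)\neq0$ by induction on $n$. For $n=0$ it is the empty word.

If $\Phi$ is reducible, then $q=q_1q_2$ according to an orthogonal splitting of $N$. The flags for $q$ are obtained by interleaving flags for $q_1$ and $q_2$. Squared distances add, and residues multiply. So $\sigma(q)$ is the shuffle product of $\sigma(q_1)$ and $\sigma(q_2)$. It is non-zero because the shuffle algebra over $\C$ has no zero divisors \cite{Ra}.

Let $\Phi$ be irreducible. By Lemma~\ref{lem:count}, it has long non-compact roots. We claim that exactly one of them maximizes $\gamma(\lambda_0)$. The grading defines an involution of the complex simple Lie algebra of type $\Phi$. Its eigenspaces $\mathfrak k$ and $\mathfrak p$ satisfy
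\[
\dim\mathfrak p-\dim\mathfrak k=2\iota(\Phi)-n=n,
\]
so the corresponding real form is split. If this form is Hermitian, then $\Phi=C_n$. Its long roots $\pm2\epsilon_i$ take distinct values at the regular point $\lambda_0$, and the claim follows. Otherwise $\mathfrak p$ is an irreducible $\mathfrak k$-module. The long non-compact roots are its extreme weights, and they form one orbit of the Weyl group of $\mathfrak k$. Since $\lambda_0$ is regular, the maximum on this orbit is attained only once.

Let $\gamma$ be the maximizing root. The hyperplane $H=\{\gamma=\gamma(\lambda_0)\}$ has $s_H=\gamma(\lambda_0)^2/|\gamma|^2$. No other polar hyperplane of $q$ has this squared distance. For long roots this is the claim just proved. For a short root, equality would make $\sqrt2$ or $\sqrt3$ rational.

On $H$, the factors of $q$ belonging to $\eta$ and $\gamma-\eta$ cancel up to sign, as in the proof of Lemma~\ref{lem:count}. So the residue of $q$ on $H$ is a non-zero multiple of the analogous function $q'$ for $\Phi\cap\gamma^\perp$. With the center of $H$ as origin, $q'$ satisfies the hypotheses in dimension $n-1$. The words of $\sigma(q)$ with first letter $s_H$ therefore add up to a non-zero multiple of $[\,s_H\,|\,\sigma(q')\,]$. This is non-zero by induction.
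\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
If $n=0$, then $p$ is a polynomial and $\cS=\{0\}$. This agrees with the theorem, since none of the spaces listed in (b) and (c) has $n=0$. Assume that $n\geq1$.

By Lemma~\ref{lem:density}, Proposition~\ref{prop:leading}(a) and Lemma~\ref{lem:RD}, every branch at $s_0$ lies in $\cN_\delta$. This is part (a).

Let $\cL$ be the set of centers of the flats $E$ of codimension $n$ with $q_E(p)\neq0$. It is $W$-invariant. We have $q_E(\Psi p)=\Psi(\lambda_E)q_E(p)$. So the leading coefficient of any branch at $s_0$ is
\begin{equation}\label{eq:coefficient}
\sum_\lambda\gamma_\lambda\Psi(\lambda),
\end{equation}
summed over the dominant $\lambda\in\cL$ with $|\lambda|^2=s_0$, with constants $\gamma_\lambda$ depending only on the path.

Fix such a point $\lambda=\lambda_E$. By Lemmas~\ref{lem:density} and~\ref{lem:nonzero}, there is $t$ with $\Res_tq_E(p)\neq0$. The flat $E$ is determined by its center, and $p$ is $W$-invariant. Hence the coefficient of $\Psi(\lambda)$ in $\Res_t(\Psi p)$ is $|W|\Res_tq_E(p)$. By Proposition~\ref{prop:leading}(b) and Lemma~\ref{lem:RD}, we have $\gamma_\lambda\neq0$ for some path. For that path, \eqref{eq:coefficient} is non-zero for suitable $f$ and $x$. It remains to determine $\cL$.

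\smallskip
\emph{The case $\delta=0$.} Here the flats of codimension $n$ are points. So $\cL$ is the set of $\lambda\in V$ with $P(\lambda)\neq0$ and
\begin{equation}\label{eq:L}
\#\{\beta\in\Sigma_{\rm o}^+:\lambda_\beta-b_\beta\in\Z\}-\#\{\beta\in\Sigma_{\rm o}^+:\lambda_\beta-b_\beta\in\tfrac12+\Z\}=r.
\end{equation}
Let $\lambda\in\rho+\Lambda^+$. Then $\lambda_\beta\geq b_\beta$ for all $\beta\in\Sigma_*^+$, so $P(\lambda)\neq0$. Condition \eqref{eq:L} is invariant under translation by $\Lambda$, so it suffices to check it at $\rho$.

Fix $\beta\in\Sigma_{\rm o}^+$, with reflection $r_\beta$. We have
\[
\rho_\beta-b_\beta=\sum b_\alpha\inner{\alpha}{\beta^\vee},
\]
summed over the unordered pairs $\{\alpha,-r_\beta\alpha\}$ contained in $\Sigma_*^+\setminus\{\beta\}$. In this sum $b_\alpha\in\Z$ if $m_\alpha$ is even, and $b_\alpha\in\frac12+\Z$ if $m_\alpha$ is odd. Modulo $\Z$, it therefore agrees with the same sum for $\Sigma_{\rm o}$ with all multiplicities equal to $1$. That sum is $\frac12(\operatorname{ht}\beta^\vee-1)$, where the height is taken in $\Sigma_{\rm o}^\vee$.

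So the left-hand side of \eqref{eq:L} at $\rho$ is the number of positive coroots of odd height minus the number of those of even height. The number of coroots of height $k$ equals the number of exponents of $\Sigma_{\rm o}$ which are at least $k$. Hence the difference is the number of odd exponents. Since $\Sigma_{\rm o}$ contains $r$ orthogonal roots, its Weyl group contains $-1$, and all $r$ exponents are odd. See \cite[\S\S3.19--3.20]{Hu} for these two facts. This proves (b).

\smallskip
\emph{The case $\delta=1$.} The invariant $\delta$ is additive on products. By the classification \cite[Appendix~C]{Kn2}, $X$ is the product of a possibly trivial space with $\delta=0$ and a space $X_1$. The latter belongs to $\SL(3,\R)$ or to $\SO_0(p,q)$ with $p\geq q$ both odd. The set $\cL$ of a product is the product of the corresponding sets, where $\cL$ is taken to be empty for a factor with $n=0$. By (b), it suffices to decide whether $\cL$ is empty for $X_1$.

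Let $p>q$. The roots are $\pm\epsilon_i$ and $\pm\epsilon_i\pm\epsilon_j$, and only the latter have odd multiplicity. Any $q-1$ orthogonal roots of the second kind are orthogonal to some $\epsilon_j$. So the centers in question are singular, and $\cL=\emptyset$ by Lemma~\ref{lem:density}.

In the remaining cases, $p_\beta(z)$ is a multiple of $z\tan\pi z$. For $\SL(3,\R)$, take $E=\{\lambda_\alpha=\frac12\}$ for a root $\alpha$. At its center the other two positive roots have $\lambda_\beta=\pm\frac14$, so $q_E(p)\neq0$.

For $p=q=2k+1$, take the line $E=\{(1,2,\dots,2k,y)\}$. Its order is $2k^2-2k(k-1)=2k=n$. In \eqref{eq:rest}, the product $\tan\frac{\pi(i+y)}2\tan\frac{\pi(i-y)}2$ equals $-\tan^2\frac{\pi y}2$ for even $i$ and $-\cot^2\frac{\pi y}2$ for odd $i$. So \eqref{eq:rest} is a non-zero multiple of $\prod_{i=1}^{2k}(i^2-y^2)$. It does not vanish at the center $y=0$, and hence $q_E(p)\neq0$. This proves (c). \qed

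\subsection{Examples}
By the Cartan-Helgason theorem \cite[Ch.~V, \S4]{He2}, the operator $f\mapsto f\times\varphi_\lambda$ has finite rank exactly when $\lambda\in W(\rho+\Lambda^+)$.

\begin{Ex}
Suppose that $\Sigma$ has type $C_r$ or $BC_r$, and that $\Sigma_{\rm o}$ consists of the long roots. This is the case for $\mathrm{SU}(p,q)$, $\mathrm{Sp}(p,q)$, $\SO^*(2k)$ and the two exceptional Hermitian spaces. Then \eqref{eq:L} says that $\lambda_\beta-b_\beta\in\Z$ for all long roots, which implies that $\lambda\in\rho+\Lambda$. For dominant $\lambda$, the condition $P(\lambda)\neq0$ then gives $\lambda_\beta\geq b_\beta$ for the simple roots. So $\cL=W(\rho+\Lambda^+)$. The resonances are exactly the numbers $|\rho+\mu|^2$ with $\mu\in\Lambda^+$, and all residues have finite rank. For $r\leq2$ this agrees with \cite{HP,HPP3}.
\end{Ex}

\begin{Ex}\label{ex:Sp2}
Let $G=\mathrm{Sp}(2,\R)$, which is locally isomorphic to $\SO_0(3,2)$. This is one of the cases excluded in \cite{HPP3}. Take the roots $\pm2\epsilon_i$ and $\pm\epsilon_1\pm\epsilon_2$, with $\epsilon_1,\epsilon_2$ orthonormal, so that $\rho=(2,1)$. By \eqref{eq:L}, the dominant elements of $\cL$ are the pairs of integers $\lambda_1>\lambda_2>0$ of opposite parity. Only those with $\lambda_1$ even belong to $\rho+\Lambda^+$. For instance, $s_0=13$ is a resonance which does not come from the compact dual. Its residue is a multiple of convolution with $\varphi_{(3,2)}$, and has infinite rank.
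\end{Ex}

\end{document}
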